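\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fo}{\mathfrak{o}}
\newcommand{\Fq}{\mathfrak{q}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\wt}{\widetilde}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\disc}{\mathrm{disc}}

\title[Virtual cohomology and quadratic base change]{The virtual cohomology of arithmetic lattices and quadratic base change}
\author{Claude}
\date{Autonomous unpublished manuscript}

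\begin{document}

\begin{abstract}
In this paper, we determine which cohomological representations occur in a given commensurability class of cocompact arithmetic lattices, for all real forms of type $B_n$, $C_n$, $G_2$, $F_4$, $E_7$, $E_8$ and for the complex groups of type $G_2$, $F_4$, $E_8$. All of them occur, in every class. The analogous statement for congruence subgroups is known to fail in types $A_n$ and $D_4$. We obtain the representations by descending a degenerate Eisenstein series along a quadratic extension, and we exclude cancellation in the twisted trace formula by a $2$-adic argument.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a number field with ring of adeles $\BA$. Let $G$ be an absolutely almost simple, simply connected, anisotropic group over $F$ such that $G_\infty=\prod_{v\mid\infty}G(F_v)$ is not compact. For a torsion-free arithmetic subgroup $\Gamma$ of $G(F)$, Matsushima's formula reads
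\begin{equation}\label{eq:Matsushima}
H^*(\Gamma,\BC)=\bigoplus_{\pi}H^*(\Fg,K;\pi)^{\oplus m(\pi,\Gamma)},
\end{equation}
where $m(\pi,\Gamma)$ is the multiplicity of $\pi$ in $L^2(\Gamma\backslash G_\infty)$. An irreducible unitary representation $\pi$ is called {\it cohomological} if $H^*(\Fg,K;\pi)\ne0$. By Vogan and Zuckerman \cite{VZ84}, these are the modules $A_\Fq$ attached to the $\theta$-stable parabolic subalgebras $\Fq$.

Our aim is to decide, for a given $G$, which $A_\Fq$ satisfy $m(A_\Fq,\Gamma)>0$ for some congruence subgroup $\Gamma$. Discrete series always do, by \cite{DW78}. For the other modules the answer can depend on $G$ and not only on $G_\infty$. There are congruence lattices with $H^1\neq 0$ in $\mathrm{SU}(n,1)$ and in $\mathrm{SO}(7,1)$. On the other hand, $H^1$ vanishes for all congruence subgroups of certain unitary groups of division algebras \cite{Cl93}, and for all trialitarian congruence lattices in $\mathrm{SO}(7,1)$ \cite{BC17}. We show that nothing of this kind happens for a real form whose Dynkin diagram has no symmetry.

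\begin{thm}\label{thm:Lie}
Let $\CG$ be a connected non-compact simple linear Lie group. Assume that $\CG$ is either a real form of type
\begin{equation}\label{eq:types}
B_n,\ C_n\ (n\geq2),\quad G_2,\quad F_4,\quad E_7,\quad E_8,
\end{equation}
or a complex group of type $G_2$, $F_4$ or $E_8$. Let $\Gamma$ be any cocompact arithmetic lattice in $\CG$.

Then there is a subgroup $\Gamma'$ of finite index in $\Gamma$ such that every cohomological representation of $\CG$ occurs in $L^2(\Gamma'\backslash\CG)$. One may take $\Gamma'$ to be the intersection of $\Gamma$ with a congruence lattice.
\end{thm}

This determines all the virtual Betti numbers of these lattices.

\begin{cor}\label{cor:Betti}
Let $\CG$ and $\Gamma$ be as in Theorem \ref{thm:Lie}. If some non-trivial cohomological representation of $\CG$ has cohomology in degree $j$, then $b_j(\Gamma')$ is unbounded as $\Gamma'$ runs over the subgroups of finite index. Otherwise $b_j(\Gamma')$ is always the $j$-th Betti number of the compact dual symmetric space.
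\end{cor}

For example, every closed Cayley hyperbolic manifold has finite covers with arbitrarily large Betti numbers in each degree from $4$ to $12$.

Let us compare this with earlier work. For classical groups, many $A_\Fq$ were constructed by theta lifting in \cite{Ka77}, \cite[Chapter VIII]{BW00} and \cite{Li92}, and Arthur's multiplicity formula is available for certain inner forms \cite{Ta19}. Geometric cycles give classes in special degrees. See \cite{MR81} and the survey \cite{Sc10}, and see \cite{Wa10} for $G_2$. Cycles of dimension $4$ in every cocompact commensurability class of $F_{4(-20)}$ are obtained in \cite{Cay26}. Lefschetz numbers of Cartan-like automorphisms were used to produce cohomology in \cite{RS89} and \cite{BLS96}, without singling out a prescribed non-tempered module.

Theorem \ref{thm:Lie} is a special case of an adelic statement. Suppose that $G$ is of a type in \eqref{eq:types}, so that it is an inner form of a split group $G^*$. Let $P=MN$ be a standard parabolic subgroup of $G^*$. At a real place, we say that $A_\Fq$ is {\it of type $P$} if $\Fq$ is conjugate to the Lie algebra of $P$ over $\BC$. At a complex place there is a single representation of type $P$, given in \eqref{eq:IP}. Consider the following condition.
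\begin{itemize}
\item[(CM)] There is a CM field $k$, with maximal totally real subfield $F_0\subset F$, such that $G$ is split at every finite place of $F$ which splits in $E=Fk$.
\end{itemize}
It holds if $F$ is totally real, by weak approximation. It also holds in types $G_2$, $F_4$ and $E_8$, where $G$ is split at all finite places.

\begin{thm}\label{thm:adelic}
Assume that $G$ is of a type in \eqref{eq:types} and satisfies {\rm (CM)}. Fix $P$, and for each archimedean place $v$ let $A_v$ be any cohomological representation of $G(F_v)$ of type $P$.

Then $\otimes_vA_v$ is the archimedean component of an irreducible subrepresentation of $L^2(G(F)\backslash G(\BA))$.
\end{thm}

This agrees with Arthur's conjectures \cite{A89}. To prove it, we take a Hecke character $\chi$ of $M(\BA_E)$ which is inverted by the generator $\sigma$ of $\mathrm{Gal}(E/F)$. As in Clozel's construction in \cite{Cl87}, its infinity type comes from $k$. The representation $\Ind_P\chi$ is $\sigma$-stable, and it enters the discrete part of the twisted trace formula with coefficient $\pm2^{-r}$, where $r$ is the dimension of the center of $M$. For general linear groups, terms of this kind account for automorphic induction in \cite{L80} and \cite{AC89}.

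The main difficulty is that other terms might cancel this one. For $\mathrm{GL}_n$ this is prevented by the classification theorem of Jacquet and Shalika, and no substitute is available for $E_8$. We use test functions whose twisted traces are integers, and which have odd trace on $\Ind_P\chi$. All the other terms then lie in $2^{1-r}\BZ$, so they cannot cancel it. A second difficulty is that Adams--Johnson packets of different types overlap. The same $2$-adic estimate shows that no member of the packet of type $P$ is lost. Only the regular elliptic terms of the trace formulas are stabilized, so the weighted fundamental lemma is not used.

Remark that we do not treat the types $A_n$, $D_n$ and $E_6$, and that for the complex groups of type $B_n$, $C_n$ and $E_7$ we obtain only the commensurability classes satisfying (CM).

We close the introduction with a plan of the paper. Section \ref{sec:arch} collects the character identities at the archimedean places. In Section \ref{sec:local}, we construct the local test functions. In Section \ref{sec:spectral}, we compute the $2$-adic leading term of the twisted trace formula. In Section \ref{sec:comparison}, we compare the trace formulas and prove the results stated above.

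\section{Cohomological representations}\label{sec:arch}

In this section, we recall the packets of cohomological representations and their base change. Then we show that their characters are determined near the identity.

\subsection{Notation}
Fix a split maximal torus $T$ and a Borel subgroup $B\supset T$ of $G^*$. The Weyl group $W$ contains $-1$. For a standard parabolic subgroup $P=MN$, denote by $W_M$ the Weyl group of $M$ and by $\Phi_M^+$ its set of positive roots. Let $2\rho_P$ be the sum of the roots in $N$, which is a rational character of $M$. All inductions are normalized.

Let $E/F$ be a quadratic extension with non-trivial automorphism $\sigma$, and put $E_v=E\otimes_FF_v$. For $\delta\in G^*(E_v)$, the element $\delta\sigma(\delta)$ determines a stable conjugacy class $N\delta$ in $G^*(F_v)$. We call $\delta$ strongly regular or elliptic if $N\delta$ is so. Only strongly regular orbital integrals will be considered.

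For a $\sigma$-stable irreducible representation $\Pi$ of $G^*(E_v)$, choose an involution $A$ intertwining $\Pi$ and $\Pi\circ\sigma$. The twisted character $\wt\Theta_\Pi(\phi)=\tr(\Pi(\phi)A)$ is then well defined up to sign.

A function on $G^*(F_v)$ is a {\it transfer} of a function on $G^*(E_v)$ if their stable (twisted) orbital integrals agree at the norms and the former vanish at the other classes. Transfer from $G(F_v)$ is defined in the same way. A function is {\it cuspidal} if its (twisted) orbital integrals vanish on the non-elliptic classes. It is {\it stabilizing} if in addition they are constant on every stable class. Archimedean test functions are taken to be $K$-finite.

\subsection{Packets and base change}
Consider the real points of a simply connected semisimple group. By \cite{SR99}, every irreducible unitary representation having the infinitesimal character of the trivial representation is some $A_\Fq$. We call this infinitesimal character {\it trivial}. For $G^*(\BC)$ these representations are, by \cite{En79},
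\begin{equation}\label{eq:IP}
I_P=\Ind_{P(\BC)}^{G^*(\BC)}\big((z/|z|)\circ2\rho_P\big),
\end{equation}
one for each standard $P$. Since $-1\in W$, each $I_P$ is stable under complex conjugation.

For a real place $v$, we use the following results of Adams and Johnson (\cite{AJ87}, see also \cite[Section 9]{Ko90}). There is a stable virtual character
\begin{equation}\label{eq:AJ}
\Theta_{P,v}=\sum_{A}\pm\Theta_A
\end{equation}
of $G(F_v)$, in which every cohomological representation $A$ of type $P$ appears exactly once. Write $\Theta^*_{P,v}$ for the same sum on $G^*(F_v)$. If $f^*$ is a transfer of a function $f$ on $G(F_v)$, then
\begin{equation}\label{eq:inner}
\Theta_{P,v}(f)=\pm\Theta^*_{P,v}(f^*).
\end{equation}
Denote by $\wt\Theta_{P,v}$ the twisted character of $I_P$. For strongly regular $\delta$, one has
\begin{equation}\label{eq:Johnson}
\wt\Theta_{P,v}(\delta)=\pm\Theta^*_{P,v}(N\delta).
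\end{equation}
This is due to Clozel \cite{Cl82} when $P=B$, and to Johnson \cite{J90} in general. The signs do not depend on $f$ or $\delta$.

For a complex place $v$, let $\Theta_{P,v}=\Theta^*_{P,v}$ be the character of $I_P$, and let $\wt\Theta_{P,v}$ be the twisted character of $I_P\otimes I_P$. Then \eqref{eq:AJ}, \eqref{eq:inner} and \eqref{eq:Johnson} hold trivially.

\subsection{Characters near the identity}
The identity \eqref{eq:Johnson} involves only the norms. Since squares are norms, the next lemma shows that this is enough for our purpose.

\begin{lm}\label{lm:germ}
Let $\CG$ be the group of real points of a simply connected semisimple group. A linear combination of characters of cohomological representations of $\CG$ which vanishes near the identity is zero.
\end{lm}

\begin{proof}
Under the Beilinson--Bernstein localization, $A_\Fq$ corresponds to the constant sheaf on a smooth closed $K_\BC$-stable subvariety of the flag variety, namely the inverse image of the closed orbit $K_\BC\cdot\Fq$ (see \cite{HMSW87}). Decompose this subvariety into orbits. It follows that the character of $A_\Fq$ is a combination of the standard characters attached to $K_\BC$-orbits {\it with the trivial local system}. So it suffices to prove that these standard characters are linearly independent near the identity.

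The orbits correspond bijectively to the pairs consisting of a conjugacy class of Cartan subgroups $H$ and a $W(\CG,H)$-orbit of half-sums $\lambda$ of positive roots. The standard character of $(H,\lambda)$ vanishes on the Cartan subgroups which are not conjugate to $H$ and whose split rank is at most that of $H$. On a chamber of $H$ near the identity, its Weyl numerator is a combination of the $e^{y\lambda}$, $y\in W(\CG,H)$, with non-zero coefficients. Given a non-trivial relation, restrict it to a Cartan subgroup of minimal split rank among those involved. This contradicts the linear independence of distinct exponentials.
\end{proof}

\section{Local test functions}\label{sec:local}

From now on, fix a proper standard parabolic subgroup $P=MN$, and let $r$ be the dimension of the center of $M$. Over a $p$-adic field with ring of integers $\Fo$, we say that a unitary character $\chi$ of $M$ is {\it in general position} if the stabilizer of $\chi|_{T(\Fo)}$ in $W$ is $W_M$.

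In that case, no non-trivial element of $N_W(M)/W_M$ fixes the discrete series $\chi\St_M$, where $\St_M$ is the Steinberg representation. Hence $\Ind_P\chi\St_M$ is irreducible. So is its Aubert dual $\Ind_P\chi$, by \cite{Au95}.

\subsection{Non-split places}
We consider two cases.
\begin{enumerate}
\item[(a)] The place $v$ is finite, $E_v$ is a field, and $\chi$ is a character of $M(E_v)$ in general position with $\chi\circ\sigma=\chi^{-1}$. Put $\Pi=\Ind_P\chi$ and $\Pi^t=\Ind_P\chi\St_M$.
\item[(b)] The place $v$ is real and $E_v=\BC$. Put $\Pi=I_P$ and $\Pi^t=I_B$.
\end{enumerate}

\begin{lm}\label{lm:odd}
There is a cuspidal function $\phi$ on $G^*(E_v)$ such that $\wt\Theta_{\Pi'}(\phi)$ is an integer for every $\sigma$-stable irreducible $\Pi'$, and $\wt\Theta_\Pi(\phi)$ is odd.

In Case {\rm (b)}, the function $\phi$ is stabilizing. Moreover, up to sign, a pseudo-coefficient of a discrete series of $G^*(\BR)$ with trivial infinitesimal character is a transfer of $\phi$.
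\end{lm}

\begin{proof}
In both cases $\Pi^t$ is irreducibly induced from a discrete series of a Levi subgroup, whose stabilizer in the relative Weyl group is trivial. This discrete series is fixed by $(-1)\cdot\sigma$, which acts by $-1$ on the cocharacters of the center of the Levi subgroup. Thus $\Pi^t$ is an elliptic twisted tempered representation.

By \cite[Section 7]{MW18}, it has a twisted pseudo-coefficient $\phi$. This is a cuspidal function with twisted trace $1$ on $\Pi^t$ and $0$ on every other $\sigma$-stable standard module. On the elliptic set, its twisted orbital integrals are proportional to the complex conjugate of $\wt\Theta_{\Pi^t}$.

Let $m$ be the matrix of multiplicities of irreducible representations in standard modules. Let $\wt m$ be the matrix expressing the twisted characters of the $\sigma$-stable standard modules in terms of those of the $\sigma$-stable irreducible representations. Both are unitriangular with finite blocks. Each entry of $\wt m$ has the form $m_+-m_-$, where $m_++m_-$ is the corresponding entry of $m$. Hence $\wt m^{-1}$ is integral. Since $\wt\Theta_{\Pi'}(\phi)$ is the entry of $\wt m^{-1}$ at $(\Pi',\Pi^t)$, it is an integer.

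The matrices $m$ and $m^{-1}$ are invariant under $\sigma$. In an entry of $m\cdot m^{-1}$ indexed by two $\sigma$-stable representations, the terms indexed by non-stable representations occur in equal pairs. Therefore $\wt m^{-1}$ is congruent modulo $2$ to the restriction of $m^{-1}$ to the $\sigma$-stable indices. It remains to see that $\Pi^t$ has odd coefficient in the ordinary expansion of $\Pi$ in standard modules.

In Case (a), the trivial representation of $M$ is an alternating sum of the representations $\Ind_Q^M\St_L\,\delta_Q^{1/2}$, where $Q=LU$ runs over the standard parabolic subgroups of $M$. Twist this by $\chi$ and induce to $G^*$. The term $Q=M$ gives $\pm\Pi^t$, and the other terms give non-tempered standard characters.

In Case (b), let $\rho_M$ be the half-sum of $\Phi_M^+$. Weyl's character formula for $M$ expresses $I_P$ as the alternating sum of the principal series with parameters $(\rho_P+\rho_M,-\rho_P+y\rho_M)$, $y\in W_M$. Exactly one of them is tempered, and it is $I_B$. So the coefficient is $\pm1$ in both cases.

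Finally, in Case (b), the function $\wt\Theta_{\Pi^t}$ depends only on the norm by \eqref{eq:Johnson}, so $\phi$ is stabilizing. By \cite{Cl82}, the stable character of a tempered packet takes, on a transfer of $\phi$, the value $\pm\wt\Theta_{\Pi'}(\phi)$, where $\Pi'$ is the base change of the packet. The only packet with base change $I_B$ is the discrete packet with trivial infinitesimal character. Stable orbital integrals are determined by the stable tempered characters, and the last assertion follows.
\end{proof}

\subsection{A split place}
The next lemma has two uses. It limits the Levi subgroups on the spectral side, and it removes the singular terms from the geometric side.

\begin{lm}\label{lm:split}
Let $v$ be finite, let $\chi$ be a character of $M(F_v)$ in general position, and put $I=\Ind_P\chi$.
\begin{enumerate}
\item Let $L$ be a standard Levi subgroup and $\tau$ an irreducible unitary representation of $L(F_v)$. If $I$ is a constituent of the representation induced from $\tau$, then $yMy^{-1}\subset L$ for some $y\in W$. If equality holds, then $\tau$ is a character.
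\item Let $J$ be a principal congruence subgroup with $I^J\neq0$, and let $\CF$ be a finite set of irreducible representations different from $I$. There is a $J$-bi-invariant function $f$, supported on strongly regular elements, with trace $1$ on $I$ and trace $0$ on $\CF$.
\end{enumerate}
\end{lm}

\begin{proof}
The character $\eta=\chi\delta_{B\cap M}^{-1/2}$ of $T(F_v)$ has trivial stabilizer in $W$. Hence each $y\eta$ is an exponent, that is, a constituent of the normalized Jacquet module, of exactly one irreducible representation of $G^*(F_v)$, and it has multiplicity one there. The same holds for $L(F_v)$. By the geometric lemma, the exponents of $I$ with respect to a Borel subgroup $B'\supset T$ are the $y\eta$ such that $y\Phi^+_M$ is positive for $B'$.

For Part (1), let $LU$ be the standard parabolic subgroup and $LU^-$ its opposite. Since $\tau$ is unitary, $I$ embeds in the representations induced from $\tau$ along both of them. By Frobenius reciprocity, an exponent $y\eta$ of $\tau$ is an exponent of $I$ for both $(B\cap L)U$ and $(B\cap L)U^-$. Thus $y\Phi_M^+\subset\Phi_L^+$. If $yMy^{-1}=L$, then $\tau$ and the character $y\chi$ share the exponent $y\eta$, so they coincide.

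For Part (2), let $a\in T(F_v)$ satisfy $|\alpha(a)|<1$ for all positive roots $\alpha$. By \cite{Ca77}, every element of $JaJ$ is conjugate to an element of $a(T\cap J)$, hence is strongly regular. Also, the trace of the characteristic function of $JaJ$ on an irreducible representation is $c(a)\sum\eta'(a)$. Here $c(a)>0$ depends only on $a$, and $\eta'$ runs over the exponents trivial on $T\cap J$. These elements $a$ form a semigroup generating $T(F_v)$, so distinct characters are linearly independent on them. A suitable combination of the characteristic functions therefore isolates $\eta$ from the finitely many other exponents of $I$ and of the members of $\CF$.
\end{proof}

\section{The discrete part of the twisted trace formula}\label{sec:spectral}

In this section, we assume the hypotheses of Theorem \ref{thm:adelic}. We choose the global data and evaluate the twisted trace formula modulo $2^{1-r}\BZ$.

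\subsection{The global data}

\begin{lm}\label{lm:compact}
There is a real place $v_0$ such that $G(F_{v_0})$ is compact.
\end{lm}

\begin{proof}
In Bourbaki's numbering, take the node $1$, $2$, $1$, $4$, $1$, $8$ for the types $B_n$, $C_n$, $G_2$, $F_4$, $E_7$, $E_8$ respectively. By the tables in \cite{Ti66}, this node is distinguished for every form over a $p$-adic field and for every non-compact real form. If no $G(F_v)$ were compact, the corresponding variety of parabolic subgroups would have points everywhere locally. It would then have a rational point by \cite{Ha68}. But $G$ is anisotropic.
\end{proof}

In particular $E=Fk$ is a totally imaginary quadratic extension of $F$. Let $S'$ be the set of archimedean places of $F$ other than $v_0$. Let $S_1$ consist of the finite places where $G$ is not split, together with two finite places $u,u'$ which are inert in $E$ and where $G$ is split. By (CM), no place of $S_1$ splits in $E$. Fix also a finite place $v_1$ which splits in $E$.

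The rational characters of $M$ have a basis $\varpi_1,\dots,\varpi_r$ consisting of fundamental weights. Write $2\rho_P=\sum n_i\varpi_i$. Let $\xi$ be a Hecke character of $k$ which has infinity type $z/|z|$ along a CM type, and whose restriction to $F_0$ is the quadratic character of $k/F_0$. For Hecke characters $\mu_1,\dots,\mu_r$ of $E$ of finite order, define
\begin{equation}\label{eq:chi}
\chi_i=(\xi\circ N_{E/k})^{n_i}\cdot\frac{\mu_i}{\mu_i\circ\sigma},
\qquad
\chi=\prod_{i=1}^r\chi_i\circ\varpi_i .
\end{equation}
Then $\chi$ is an automorphic character of $M(\BA_E)$ with $\chi\circ\sigma=\chi^{-1}$. Every archimedean component of $\Ind_P\chi$ is $I_P$.

We may prescribe the $\mu_i$ on the units at the places above $S_1\cup\{v_1\}$. At each of these places, the characters $\mu/(\mu\circ\sigma)$ have unbounded order on the units. So we can make the orders of $\chi_1,\dots,\chi_r$ on the units large and rapidly increasing. Then these characters satisfy no multiplicative relation with small exponents. An element of $W$ fixing $\chi$ on $T(\Fo)$ must therefore fix every $\varpi_i$. Hence we may assume that $\chi$ is in general position above $S_1\cup\{v_1\}$.

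\begin{lm}\label{lm:rigid}
Let $\chi'$ be a unitary automorphic character of $T(\BA_E)$. Suppose that $\chi'_w\in W\chi_w$ for almost all places $w$ of $E$ which are split over $F$. Then $\chi'\in W\chi$.
\end{lm}

\begin{proof}
View $(\chi,\chi')$ as a homomorphism from the idele class group of $E$ to $\widehat T\times\widehat T$. Let $C$ be the closure of its image, a compact Lie group. The places in question have density one, so their uniformizers have dense image in $C$, by Hecke's equidistribution theorem. Thus $C$ is covered by the graphs of the elements of $W$, and each connected component of $C$ lies in one graph.

If a component lies in the graph of $y$, then so does $C^\circ$. The first projection of $C^\circ$ contains the image of the unit circle under $2\rho_P$, whose pointwise stabilizer is $W_M$. Hence all these $y$ lie in a single coset $y_0W_M$. Since $W_M$ fixes $\chi$, we get $\chi'=y_0\chi$.
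\end{proof}

Let $S_2$ be the set of the finite places outside $S_1\cup\{v_1\}$ at which $E$ or $\chi$ is ramified. We single out a constituent $\Pi=\otimes\Pi_v$ of $\Ind_P\chi$.

At the archimedean places and at $S_1\cup\{v_1\}$, the local induced representation is irreducible. For $v\in S_2$, fix a $\sigma$-invariant Whittaker datum. The representation $\Ind_P\chi_v\St_M$ has a unique generic constituent, and it has multiplicity one. Let $\Pi_v$ be its Aubert dual. At the remaining places, let $\Pi_v$ be the unramified constituent. Then $\Pi$ is $\sigma$-stable and has multiplicity one in $\Ind_P\chi$.

\subsection{The spectral terms}
For a standard Levi subgroup $L$, put $W(L)=N_W(L)/W_L$. Let $\Fa_L$ be the real vector space spanned by the cocharacters of the center of $L$. Denote by $\mathcal I_L$ the part with trivial infinitesimal character of the representation induced from the discrete spectrum of $L$ over $E$. By \cite[Section 4]{A88}, the corresponding part of the discrete term of the twisted trace formula is
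\begin{equation}\label{eq:disc}
\wt I_\disc(\phi)=\sum_L\frac1{|W(L)|}\sum_{s}\frac{\tr\big(\mathcal I_L(\phi)M(s,0)\sigma\big)}{|\det(s-1)_{\Fa_L}|}.
\end{equation}
Here $L$ runs over representatives of the conjugacy classes of Levi subgroups, and $s$ runs over the elements of $W(L)$ without non-zero fixed vectors in $\Fa_L$. The intertwining operators $M(s,0)$ define an action of $W(L)$ commuting with $\sigma$.

The infinitesimal character is regular, so $W(L)$ permutes freely the discrete representations $\tau$ of $L(\BA_E)$ contributing to $\mathcal I_L$. The $\tau$-isotypic part $\mathcal I_{L,\tau}$ contributes to the trace only if $s\sigma\tau\cong\tau$. In that case $s^2$ fixes $\tau$, so $s^2=1$. Hence $s$ is the unique element of $W(L)$ acting by $-1$ on $\Fa_L$, and $M(s,0)\sigma$ is an involution of $\mathcal I_{L,\tau}$. Thus \eqref{eq:disc} becomes
\begin{equation}\label{eq:disc2}
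\wt I_\disc(\phi)=\sum_{(L,\tau)}2^{-\dim\Fa_L}\sum_{\Pi'}n(L,\tau,\Pi')\,\wt\Theta_{\Pi'}(\phi).
\end{equation}
The outer sum is over the conjugacy classes of pairs fixed by $(-1)\cdot\sigma$. The coefficient $n(L,\tau,\Pi')$ is the trace of an involution on the multiplicity space of $\Pi'$ in $\mathcal I_{L,\tau}$. It is therefore an integer, and
\begin{equation}\label{eq:one}
n(M,\chi,\Pi)=\pm1.
\end{equation}

\subsection{The leading term}
We now choose $\phi_v$ for all $v\notin S'$. For $v\in S_1\cup\{v_0\}$, take the function of Lemma \ref{lm:odd}.

Choose a $\sigma$-stable compact open subgroup $\prod K_v$ of the finite adelic points of $G^*$ over $E$, which fixes a non-zero vector of $\Pi$. We require that $K_v$ be the standard hyperspecial subgroup outside $S_1\cup S_2\cup\{v_1\}$, that $\phi_v$ be $K_v$-bi-invariant for $v\in S_1$, and that $K_{v_1}=J\times J$ for a principal congruence subgroup $J$. Only finitely many triples $(L,\tau,\Pi')$ in \eqref{eq:disc2} have this level. Call them {\it relevant}.

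Suppose that a relevant $\tau$ is a character whose restriction to $T$ is not in $W\chi$. By Lemma \ref{lm:rigid}, there is a split place $v\notin S_2\cup\{v_1\}$ at which the corresponding $\Pi'$ satisfy $\Pi'_v\not\cong\Pi_v$. For each such $\tau$, add one such place to $S_2$, without changing $K_v$.

For $v\in S_2\cup\{v_1\}$, take a $K_v$-bi-invariant $\phi_v$ with twisted trace $1$ on $\Pi_v$, and with twisted trace $0$ on all the other relevant $\Pi'_v$. It exists by the linear independence of twisted characters. At $v_1$, we take $\phi_{v_1}=f\otimes e_J$, where $f$ is given by Part (2) of Lemma \ref{lm:split} and $e_J$ is the idempotent of $J$. Then $\phi_{v_1}$ is supported on strongly regular elements. At all the other finite places, take the unit of the spherical Hecke algebra.

For a tuple $\bP=(P_v)_{v\in S'}$ of standard parabolic subgroups, put $\wt\Theta_\bP=\otimes_{v\in S'}\wt\Theta_{P_v,v}$. Define $\Theta_\bP$ and $\Theta^*_\bP$ in the same way. Let $\bP_0$ be the tuple with all entries equal to $P$.

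\begin{pro}\label{pro:leading}
With these choices, there are integers $b_\bP$ such that for all $\phi_{S'}$
$$
\wt I_\disc(\phi)=2^{-r}\sum_\bP b_\bP\,\wt\Theta_\bP(\phi_{S'}).
$$
Moreover, $b_\bP$ is odd if and only if $\bP=\bP_0$.
\end{pro}

\begin{proof}
Each relevant $\Pi'$ is unitary with trivial infinitesimal character, so its twisted character at $S'$ is some $\pm\wt\Theta_\bP$. Its twisted trace on $\otimes_{v\notin S'}\phi_v$ is an integer.

Suppose that this integer is not zero. Then $\Pi'_{v_1}\cong\Pi_{v_1}$. By Part (1) of Lemma \ref{lm:split}, the group $L$ contains a conjugate of $M$, so $\dim\Fa_L\leq r$. The terms with $\dim\Fa_L<r$ contribute even integers to the $b_\bP$.

If $\dim\Fa_L=r$, then $\tau$ is a character at a place above $v_1$. By strong approximation for the derived group of $L$, it is a character globally. By the choice of $S_2$, its restriction to $T$ is $y\chi$ for some $y\in W$. The coroots on which $y\chi$ is trivial are those of $yMy^{-1}$. Hence $(L,\tau)$ is conjugate to $(M,\chi)$, and the choice of the functions at $S_2$ forces $\Pi'\cong\Pi$. By \eqref{eq:one} and Lemma \ref{lm:odd}, this single term contributes an odd integer to $b_{\bP_0}$, and nothing to the other $b_\bP$.
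\end{proof}

\section{Comparison of trace formulas}\label{sec:comparison}

In this section, we carry Proposition \ref{pro:leading} first to $G^*$ and then to $G$.

\subsection{Matching functions}
For $v\notin S'$, we choose a transfer $f_v^*$ of $\phi_v$ to $G^*(F_v)$, and a function $f_v$ on $G(F_v)$ of which $f_v^*$ is a transfer. The transfers exist at the finite places by \cite[Chapter 3]{La99}. At almost all places we take the unit element, by \cite{Ko86b}.

For $v\in S_1$, the stable orbital integrals of $f_v^*$ are supported on the elliptic set. By \cite[Proposition 3.5]{A96} (see also \cite[I.4.12]{MW16}), a cuspidal function on a $p$-adic group can have any prescribed cuspidal transfer to the quasi-split inner form, with zero transfer to all the other elliptic endoscopic groups. So $f_v$ exists, and we may take both $f_v$ and $f^*_v$ to be stabilizing.

At $v_0$, we take $f^*_{v_0}$ to be the signed pseudo-coefficient of Lemma \ref{lm:odd}, and $f_{v_0}$ to be a suitable constant on the compact group $G(F_{v_0})$. At the other finite places $G$ is split, and we put $f_v=f^*_v$. At $S'$ the functions will vary. There, $K$-finite transfers exist by \cite[IV.3.4]{MW16}.

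Let $D^*(f^*_{S'})$ be the part with trivial infinitesimal character of the discrete term of the trace formula of $G^*$, evaluated at $f^*=\otimes f_v^*$. Similarly, put
\begin{equation}\label{eq:D}
D(f_{S'})=\sum_\pi m(\pi)\tr\pi(f),
\end{equation}
where $\pi$ runs over the constituents of $L^2(G(F)\backslash G(\BA))$ with trivial infinitesimal character. Both $D^*$ and $D$ are finite linear combinations of characters of cohomological representations.

\begin{pro}\label{pro:comparison}
The distribution $D^*$ is stable. There are non-zero constants $c_1,c_2$ such that
$$
D^*(f^*_{S'})=c_1\wt I_\disc(\phi)\quad\text{and}\quad D(f_{S'})=c_2D^*(f^*_{S'})
$$
whenever $f^*_{S'}$ is a transfer of $\phi_{S'}$ and of $f_{S'}$, respectively.
\end{pro}

\begin{proof}
The three test functions are cuspidal at $u$ and $u'$, and their orbital integrals at $v_1$ are supported on strongly regular elements. By Arthur's simple trace formula \cite[Theorem 7.1]{A88}, the full discrete term of each trace formula equals the sum of its strongly regular elliptic terms. In the twisted case, the hypotheses of \cite{A88} are supplied by \cite{Ro88}, \cite{KR00} and \cite{DM08}.

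Apply the pre-stabilization of these terms. See \cite{Ko86a}, and see \cite[Chapter 6]{KS99} or \cite[Chapter 4]{La99} for the twisted case. Since $G^*$ is simply connected, each of the three sums is a non-zero constant times
$$
\sum_{\gamma}\ \sum_{\kappa\in\widehat{Z}_\gamma^{\,\mathrm{Gal}(\overline F/F)}}\ \prod_vO^\kappa_{\gamma,v}.
$$
Here $\gamma$ runs over the strongly regular elliptic stable classes of $G^*(F)$, the torus $Z_\gamma$ is the centralizer of $\gamma$, and $O_{\gamma,v}^\kappa$ is the local $\kappa$-orbital integral of the test function.

Take $v=v_0$ in the twisted case, and $v=u$ in the other two cases. Then $O^\kappa_{\gamma,v}=0$ unless $Z_\gamma$ is anisotropic over $F_v$. For such $\gamma$, every $\kappa\neq1$ defines a non-trivial character of $H^1(F_v,Z_\gamma)$. The sets $H^1(\BC,G^*)$ and $H^1(F_u,G^*)$ are trivial. Hence the local classes above $\gamma$, if there are any, form a torsor under the whole group $H^1(F_v,Z_\gamma)$. The test function at $v$ is stabilizing, so $O^\kappa_{\gamma,v}=0$ for $\kappa\neq1$.

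Only the stable orbital integrals remain, and they agree by the choice of the functions. So the full discrete terms are proportional, and that of $G^*$ depends only on the stable orbital integrals of $f^*_{S'}$.

Transfer at $S'$ is compatible with infinitesimal characters, hence with multipliers. We may therefore separate the infinitesimal characters in these identities by the multiplier argument of \cite[Chapter 2, Section 15]{AC89}. The trivial infinitesimal characters correspond only to each other, and the proposition follows.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:adelic}]
If $P=G^*$, the trivial representation will do. So let $P$ be proper. Combining Propositions \ref{pro:leading} and \ref{pro:comparison} with \eqref{eq:Johnson} and the twisted Weyl integration formula, we obtain
\begin{equation}\label{eq:Dstar}
D^*=c\sum_\bP\pm b_\bP\,\Theta^*_\bP,\qquad c\neq0,
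\end{equation}
as functions on the strongly regular norms in $\prod_{v\in S'}G^*(F_v)$. Every strongly regular element near the identity is a norm, and both sides are combinations of cohomological characters. By Lemma \ref{lm:germ}, the identity \eqref{eq:Dstar} holds everywhere.

By Proposition \ref{pro:comparison} and \eqref{eq:inner}, it follows that
$$
D=cc_2\sum_\bP\pm b_\bP\,\Theta_\bP .
$$
By \eqref{eq:AJ}, the character of $\otimes_{v\in S'}A_v$ has coefficient $\pm1$ in $\Theta_{\bP_0}$, and it has an integer coefficient in every other $\Theta_\bP$. Hence its coefficient in $D$ is $cc_2$ times an odd integer, which is not zero.

Thus some $\pi$ in \eqref{eq:D} satisfies $\pi_v\cong A_v$ for all $v\in S'$. At the compact place $v_0$, both $\pi_{v_0}$ and $A_{v_0}$ are trivial. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lie}]
Cohomological representations have trivial central character, so we may pass to an isogenous group. The lattice $\Gamma$ is then commensurable with the projection of an arithmetic subgroup of an anisotropic simply connected group $G$ over a number field $F$, where $G_\infty$ is the product of $\CG$ and a compact group. If $\CG$ is a real form, then $F$ is totally real. If $\CG$ is complex, then $G$ is of type $G_2$, $F_4$ or $E_8$. In both cases (CM) holds.

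A cohomological representation $A$ of $\CG$ is of some type $P$, and the trivial representation of a compact factor is of every type. By Theorem \ref{thm:adelic}, there is an automorphic representation $\pi$ with $\pi_\infty=A\otimes1$. For a compact open subgroup $K_f$ of the finite adelic points of $G$, strong approximation gives
\begin{equation}\label{eq:mult}
m(A\otimes1,G(F)\cap K_f)\geq\dim\pi_f^{K_f}.
\end{equation}
The right hand side is positive when $K_f$ is small. There are only finitely many $A$, so one $K_f$ serves for all of them. Take $\Gamma'$ to be the intersection of $\Gamma$ with the projection of $G(F)\cap K_f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Betti}]
If $A$ is not trivial, then the representation $\pi_f$ in \eqref{eq:mult} is infinite-dimensional, by strong approximation. So the multiplicity of $A$ is unbounded as $K_f$ shrinks. The trivial representation always has multiplicity one, and it contributes the cohomology of the compact dual. The corollary now follows from \eqref{eq:Matsushima}.
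\end{proof}

\end{document}
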